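# Low-degree hardness implies semidefinite programming hardness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lower bounds against low-degree polynomials are the standard evidence for statistical-computational gaps. Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer conjectured in 2017 that they imply lower bounds against the sum-of-squares hierarchy. We prove such an implication for every semidefinite relaxation in which the data enter through a linear objective.

In any Gaussian additive model, hardness at degree $D$ implies that relaxations of size $e^{\Omega(D)}$ cannot rule out a signal of half the strength. For an arbitrary planted distribution on the Boolean cube, the loss in signal strength is the square root of a logarithm.

As a consequence, we determine up to logarithmic factors the best bound that a semidefinite program of any given size certifies for a random tensor. This was open even for sum-of-squares. We also show that planted clique requires semidefinite relaxations of size $n^{\Omega(\log n)}$. The main tool is a dimension-free inequality for the negative part of a matrix-valued polynomial.

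## 1. Introduction

Kunisky, Moore and Wein [KMW] use tensor cumulants to analyse low-degree polynomials on invariant tensor problems. For order-$p$ tensor PCA with a unit-norm spike, degree-$D$ polynomials need signal strength of order $n^{p/4}D^{-(p-2)/4}$ [KWB, KMW]. Such results matter because they are believed to constrain stronger algorithms, above all the sum-of-squares (SoS) hierarchy of semidefinite programs (SDPs). We prove that they do.

### 1.1 Previous results

**General implications.** Hopkins et al. [HKP+] showed that, for noise-robust problems, an SoS refutation yields a test based on the top eigenvalue of a matrix of low-degree polynomials. Their Conjecture 1.2, often called the pseudo-calibration conjecture, says that a degree-$d$ refutation yields a *scalar* polynomial test of degree $O(d\log n)$.

Under various hypotheses, low-degree lower bounds are known to rule out statistical query algorithms [BBH+], operator-norm tests with very small error probability [KWB], constant-size subgraph counts [HKK+], and eigenvalue tests against the Gaussian orthogonal ensemble [CL]. They do not rule out all polynomial-time algorithms [Mao]. To our knowledge, no general implication for SoS was known.

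**Individual SoS lower bounds.** Barak et al. [BHK+] introduced pseudo-calibration and proved a nearly tight SoS lower bound for planted clique. For a Gaussian $p$-tensor, SoS of degree $n^{c\eta}$ has value at least $n^{p/4-\eta}$, for small $\eta$ and some constant $c>0$ [HKP+, PR]. The upper bound at degree $d$ is $n^{p/4}d^{-(p-2)/4}\operatorname{polylog}n$ [BGL, RRS]; see [KX] for the removal of logarithms. These lower bounds rest on problem-specific analyses of graph matrices.

**Arbitrary relaxations.** Lee, Raghavendra and Steurer [LRS] proved the first superpolynomial SDP size lower bounds for explicit problems. Brown-Cohen and Raghavendra [BR] treated linear programs for random constraint satisfaction. Very recently, exponential SDP lower bounds were obtained for matching [OAI] and for constraint satisfaction [KL]. We claim no priority for exponential size bounds as such.

### 1.2 Results

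Let $\mathbb S^r$ denote the real symmetric $r\times r$ matrices and $\mathbb S^r_+$ the positive semidefinite (PSD) ones. A **relaxation of size $r$** of a set $\mathcal V\subseteq\mathbb R^N$ is a set
$$\mathcal K=\pi(\mathcal L\cap\mathbb S^r_+)\supseteq\mathcal V,$$
where $\mathcal L$ is an affine subspace and $\pi$ is an affine map. Its **value** on input $y$ is
$$h_{\mathcal K}(y)=\sup_{v\in\mathcal K}\langle y,v\rangle .$$
We assume nothing about symmetry, coefficient size or constructibility. Degree-$2d$ SoS on the sphere or cube in $n$ variables is a relaxation of size at most $\binom{n+d}{d}$.

Throughout, $W$ is a standard Gaussian vector and $U$ is uniform on $\{\pm1\}^N$. For a random vector $Y$, the low-degree advantage is
$$\operatorname{Adv}_{\le D}(Y)=\sup_{\deg f\le D}\frac{\mathbb E f(Y)}{\sqrt{\mathbb E f(W)^2}},$$
with $U$ in place of $W$ on the cube. It is always at least $1$.

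**Theorem 1 (Gaussian additive models).** Let $X\in\mathbb R^N$ be any random vector with $|X|=R$, independent of $W$. Let $D\ge1$ and suppose $\operatorname{Adv}_{\le 2D}(2X+W)\le A$. Let $\mathcal K$ be any relaxation of size $r$ of the support of $X$. Then for every $t\ge0$, with probability at least $1-e^{-t^2/2}$,
$$h_{\mathcal K}(W)\ \ge\ (1-\varepsilon)R^2-(2A+t)R,\qquad \varepsilon=2A(r+N+2)\,2^{-D/2}.$$

On the planted input $X+W$, the signal has objective value $R^2+O(R)$. So if $A=o(R)$ and $D\ge10\log(rNA)\to\infty$, the relaxation gives pure noise essentially the planted value or more. It cannot certify that the signal is absent. In particular, cumulant bounds on the advantage as in [KMW] become SDP lower bounds for spiked tensor models.

**Corollary 2 (tensor PCA).** Fix $p\ge2$, and let $W\in(\mathbb R^n)^{\otimes p}$ be standard Gaussian. Let $\mathcal K$ be any relaxation of size $r\le4^n$ of $\{x^{\otimes p}:x\in\{\pm n^{-1/2}\}^n\}$. There is $c_p>0$, depending only on $p$, such that for large $n$, with probability at least $1-e^{-c_pn}$,
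$$h_{\mathcal K}(W)\ \ge\ c_p\,\frac{n^{p/4}}{(\log(r+n))^{(p-2)/4}}.$$

Thus for all $p/2\le d\le n$, degree-$2d$ SoS has value
$$\Omega_p\big(n^{p/4}\,(d\log(2en/d))^{-(p-2)/4}\big).$$
This matches [BGL, RRS] up to logarithmic factors at every degree. It also shows that no other SDP of the same size does substantially better.

**Corollary 3 (sparse PCA).** Let $W\in\mathbb R^{n\times n}$ be standard Gaussian and $k\le n$. Let $\mathcal K$ be any relaxation of size $r$ of $\{xx^\top:x\in\{0,\pm k^{-1/2}\}^n,\ |x|=1\}$. If
$$\lambda=\min\big\{\sqrt n,\ k/\sqrt{\log(r+n)}\big\}\to\infty,$$
then $h_{\mathcal K}(W)\ge c\lambda$ with probability $1-o(1)$, for an absolute constant $c>0$.

Up to logarithms, this is the trade-off achieved by the subexponential-time algorithms of [DKWB].

The next theorem makes no structural assumption on the planted distribution.

**Theorem 4 (arbitrary planted distributions).** Let $(V,Z)$ be any finitely supported random pair with $V\in\mathbb R^N$, $|V|\le R$ and $Z\in\{\pm1\}^N$. Let $1\le D\le N$, and suppose that
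$$\operatorname{Adv}_{\le4D}(Z)\le A,\qquad 0<\rho\le\frac{10^{-4}}{\sqrt{3+\log(N/D)}}.$$
Then every relaxation $\mathcal K$ of size $r$ of the support of $V$ satisfies
$$(1+\varepsilon)\,\mathbb E h_{\mathcal K}(U)\ \ge\ \rho\big(\mathbb E\langle Z,V\rangle-2AR\big)-3\varepsilon R,\qquad \varepsilon=\sqrt A\,(r+N+2)^2\,2^{-D}.$$

Here $\rho\,\mathbb E\langle Z,V\rangle$ is the planted value after each coordinate of $Z$ is resampled with probability $1-\rho$. The conjecture in [HKP+] assumes robustness to resampling with $\rho=n^{-0.01}$, which lies well inside our range.

To compare with that conjecture, let $r,N\le n^{O(d)}$ and $\mathbb E\langle Z,V\rangle\ge n^{\Omega(1)}R$. Suppose the mean value of the relaxation on null inputs is at most half the resampled planted value. Theorem 4 then gives a scalar polynomial of degree $O(d\log n)$ with advantage $n^{\Omega(1)}$. This is the conjectured conclusion.

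Finally, the clique number of a graph $G$ is the maximum of
$$\sum_iV_{ii}-\sum_{i<j,\ ij\notin E(G)}V_{ij}\tag{1}$$
over $V\in\{xx^\top:x\in\{0,1\}^n\}$.

**Theorem 5 (planted clique).** There is an absolute constant $c>0$ such that the following holds for each fixed $\eta\in(0,1/2)$. For every relaxation of $\{xx^\top:x\in\{0,1\}^n\}$ of size at most $n^{c\eta^2\log n}$, the supremum of (1) over the relaxation is at least $n^{1/2-\eta}-2$ with probability $1-o(1)$ over $G\sim G(n,1/2)$.

**Scope.** The feasible set may depend on the planted distribution but not on the observed instance. This is the model of [LRS], and it is the form of the tensor PCA lower bound in [HKP+]. The conjecture in [HKP+] also allows instance-dependent constraints and other product spaces, which we do not treat.

### 1.3 Method and notation

Pseudo-calibration [BHK+] averages true solutions against a truncated likelihood ratio. The weights are signed, so the difficulty is to prove that the resulting matrix $\Lambda(y)$ is PSD.

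We bound the negative part of $\Lambda(y)$ by the negative part of one *deterministic* block matrix $\Gamma$, built from the coefficients of $\Lambda$. The low-order corner of $\Gamma$ is a true moment matrix and hence PSD. Low-degree hardness makes the rest of $\Gamma$ exponentially small.

The proofs of these bounds adapt two classical proofs of hypercontractivity: Neveu's heat-flow argument [Nev] and Bonami's two-point argument (see [O'D]). On the dual side, they are related to the approximation of PSD-valued functions by low-degree squares in [LRS].

For symmetric $H$, write $H=H_+-H_-$ for its decomposition into positive and negative parts. We write $\|\cdot\|_q$ for Schatten norms and $\|\cdot\|_{L^q}$ for norms of random variables. If $G\succeq0$, then $H\succeq H-G$, so monotonicity of eigenvalues gives
$$\|H_-\|_q\le\|H-G\|_q.\tag{2}$$

## 2. An inequality for the negative part

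Let $H_\alpha$, $\alpha\in\mathbb N^N$, be the Hermite polynomials, defined by
$$e^{\langle x,y\rangle-|x|^2/2}=\sum_\alpha x^\alpha H_\alpha(y)/\alpha!.$$

**Theorem 6.** Let $\Lambda(y)=\sum_\alpha\mu_\alpha H_\alpha(y)/\alpha!$, where $\mu_\alpha\in\mathbb S^r$ and $\mu_\alpha=0$ for $|\alpha|>m$. Define the symmetric block matrix
$$\Gamma=\Big(\frac{\mu_{\alpha+\beta}}{\sqrt{\alpha!\,\beta!}}\Big)_{|\alpha|,|\beta|\le m}.$$
Then
$$\mathbb E\,\|\Lambda(W)_-\|_3^3\ \le\ \|\Gamma_-\|_3^3 .$$

*Proof.* For $t\in[0,1]$ put $s=1-t$ and $\Lambda_t(y)=\mathbb E\Lambda(y+\sqrt s\,W)$. Define
$$\Gamma_t(y)=\Big(\frac{s^{(|\alpha|+|\beta|)/2}}{\sqrt{\alpha!\,\beta!}}\ \partial^{\alpha+\beta}\Lambda_t(y)\Big)_{|\alpha|,|\beta|\le m}.$$
Since $\mathbb E\,\partial^\alpha\Lambda(W)=\mu_\alpha$, we have $\Gamma_0(0)=\Gamma$. Also $\Gamma_1(y)=\Lambda(y)\oplus0$.

Let $\phi(\lambda)=\max(-\lambda,0)^3$ and $F(H)=\operatorname{tr}\phi(H)$. It suffices to show that the continuous function $t\mapsto\mathbb EF(\Gamma_t(\sqrt t\,W))$ is nonincreasing.

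As $\phi$ is $C^2$, so is $F$, and $\nabla F(H)=\phi'(H)$. If $H$ has orthonormal eigenvectors $u_a$ with eigenvalues $\lambda_a$, the Daleckii–Krein formula [Bha, §V.3] gives
$$\nabla^2F(H)[B,B]=\sum_{a,b}\frac{\phi'(\lambda_a)-\phi'(\lambda_b)}{\lambda_a-\lambda_b}\,(u_a^\top Bu_b)^2,$$
where the quotient means $\phi''(\lambda_a)$ if $\lambda_a=\lambda_b$. All functions involved have polynomial growth. So by the heat equation it is enough to prove
$$(\partial_t+\tfrac12\Delta)\,F(\Gamma_t(y))\le0\qquad(0<t<1).$$

For block vectors $u=(u_\alpha)_{|\alpha|\le m}$, define
$$(J_iu)_\alpha=\sqrt{\alpha_i+1}\;u_{\alpha+e_i},$$
with blocks outside the index set equal to zero. Then $\mathcal N=\sum_iJ_i^\top J_i$ multiplies block $\alpha$ by $|\alpha|$. From the definition of $\Gamma_t$ and the identity $(\partial_t+\frac12\Delta)\Lambda_t=0$, we get
$$B_i:=\partial_{y_i}\Gamma_t=s^{-1/2}J_i\Gamma_t,\qquad (\partial_t+\tfrac12\Delta)\Gamma_t=-\frac{\mathcal N\Gamma_t+\Gamma_t\mathcal N}{2s}.$$
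Each $B_i$ is symmetric, being a derivative of a symmetric matrix.

Fix $(t,y)$. Let $(\lambda_a,u_a)$ be the eigenpairs of $\Gamma_t(y)$, and put $\nu_a=\max(-\lambda_a,0)$. The chain rule gives
$$(\partial_t+\tfrac12\Delta)F(\Gamma_t)=-\frac3s\sum_{i,a}\nu_a^3\,|J_iu_a|^2+\frac12\sum_i\nabla^2F(\Gamma_t)[B_i,B_i].\tag{3}$$
Since $B_iu_a=s^{-1/2}\lambda_aJ_iu_a$ and $B_i$ is symmetric, the first term on the right equals
$$-3\sum_{i,a}\nu_a|B_iu_a|^2=-\frac32\sum_{i,a,b}(\nu_a+\nu_b)\,(u_a^\top B_iu_b)^2.$$
On the other hand,
$$|\phi'(\lambda_a)-\phi'(\lambda_b)|=3|\nu_a^2-\nu_b^2|\le3(\nu_a+\nu_b)\,|\lambda_a-\lambda_b|,$$
and $\phi''(\lambda_a)=6\nu_a$. So the second term in (3) is at most $\frac32\sum_{i,a,b}(\nu_a+\nu_b)(u_a^\top B_iu_b)^2$. Hence (3) is nonpositive. ∎

## 3. From approximate positivity to feasible points

The next lemma turns signed weights on true solutions into feasible points. The normalization in its proof is the standard maximal-determinant one; compare [BDP].

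**Lemma 7.** Let $\mathcal X$ be finite, let $v:\mathcal X\to\mathbb R^N$, and let $\mathcal K$ be a relaxation of size $r$ of $v(\mathcal X)$. Put $\tau=r+1$. There are PSD matrices $\Phi(x)$, of a common dimension at most $\tau$ and with $\operatorname{tr}\Phi(x)\le\tau$, and a point $\bar v\in\operatorname{conv}v(\mathcal X)$, with the following property.

Given any real weights $(w_x)$, set
$$z=\sum_xw_x,\qquad m=\sum_xw_xv(x),\qquad \delta=\Big\|\Big(\sum_xw_x\Phi(x)\Big)_-\Big\|_\infty .$$
Then $z+\delta\ge0$, and whenever $h_{\mathcal K}(y)<\infty$,
$$\langle y,\,m+\delta\bar v\rangle\le(z+\delta)\,h_{\mathcal K}(y).\tag{4}$$

*Proof.* Choose $Q_x\in\mathcal L\cap\mathbb S^r_+$ with $\pi(Q_x)=v(x)$, and let $\tilde Q_x=Q_x\oplus1$. Regard these as operators on the sum $E$ of their ranges.

Among their convex combinations, choose $\bar Q=\sum_xp_x\tilde Q_x$ with the largest determinant on $E$. It is positive definite on $E$, because the uniform average is. Differentiating $\log\det$ at $\bar Q$ in the direction $\tilde Q_x-\bar Q$ gives $\operatorname{tr}(\bar Q^{-1}\tilde Q_x)\le\dim E\le\tau$. Set
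$$\Phi(x)=\bar Q^{-1/2}\tilde Q_x\bar Q^{-1/2},\qquad\bar v=\sum_xp_xv(x).$$

For $t\ge\delta$ we have $\sum_x(w_x+tp_x)\tilde Q_x\succeq0$. The last diagonal entry shows that $z+\delta\ge0$. For $t>\delta$, the matrix
$$\frac1{z+t}\sum_x(w_x+tp_x)Q_x$$
is PSD. It is an affine combination of the $Q_x$, so it also lies in $\mathcal L$. Its image $(m+t\bar v)/(z+t)$ therefore lies in $\mathcal K$. Letting $t\downarrow\delta$ gives (4). ∎

We will use an averaged form of (4). Suppose $|v(x)|\le R$ for all $x$. Intersect $\mathcal K$ with the ball of radius $R$, by adding the block
$$\begin{pmatrix}R&v^\top\\v&RI\end{pmatrix}\succeq0 .$$
Apply Lemma 7 to the result, so that now $\tau=r+N+2$. Let $h\le h_{\mathcal K}$ be the value of this smaller relaxation. It is $R$-Lipschitz.

Let $Y$ be $W$ or $U$, and let the weights depend on $Y$. Suppose $\mathbb Ez=1$ and $\|\delta\|_{L^2}\le\varepsilon$. By (4),
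$$\langle Y,m\rangle\le z\,h(Y)+\delta\,\big(h(Y)-\langle Y,\bar v\rangle\big).$$
Note that $\mathbb Eh(Y)\ge\mathbb E\langle Y,\bar v\rangle=0$ and $\|\langle Y,\bar v\rangle\|_{L^2}\le R$. Take expectations and apply Cauchy–Schwarz. Writing $\operatorname{sd}$ for standard deviation, we obtain
$$\mathbb E\langle Y,m\rangle\le(1+\varepsilon)\,\mathbb Eh+\operatorname{sd}(z)\operatorname{sd}(h)+\varepsilon\big(\operatorname{sd}(h)+R\big).\tag{5}$$

## 4. Gaussian additive models

Let $X'$ be an independent copy of $X$. We use the identities
$$\mathbb EH_\alpha(x+W)=x^\alpha,\qquad\sum_{|\alpha|=j}\frac{x^\alpha x'^\alpha}{\alpha!}=\frac{\langle x,x'\rangle^j}{j!}.$$
They give the standard formula [KWB]
$$\operatorname{Adv}_{\le2D}(2X+W)^2=\sum_{j=0}^{2D}\frac{4^j\,\mathbb E\langle X,X'\rangle^j}{j!},\tag{6}$$
in which every term is nonnegative. Define the truncated likelihood ratio
$$L_x(y)=\sum_{|\alpha|\le2D}x^\alpha H_\alpha(y)/\alpha!.$$

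**Proposition 8 (pseudo-calibration is almost PSD).** Let $X$ be finitely supported, with $\operatorname{Adv}_{\le2D}(2X+W)\le A$. Let $\Phi$ be any PSD-valued function with $\operatorname{tr}\Phi\le\tau$. Then $\Lambda(y)=\mathbb E_X[L_X(y)\Phi(X)]$ satisfies
$$\big(\mathbb E\|\Lambda(W)_-\|_3^3\big)^{1/3}\le2A\tau\,2^{-D/2}.$$

*Proof.* The coefficients of $\Lambda$ are $\mu_\alpha=\mathbb E[X^\alpha\Phi(X)]$ for $|\alpha|\le2D$, and zero otherwise. Let $\Gamma$ be as in Theorem 6. Let $\Gamma^\circ$ keep the blocks with $|\alpha|,|\beta|\le D$ and set the others to zero. Then
$$\Gamma^\circ=\mathbb E\big[e_Xe_X^\top\otimes\Phi(X)\big]\succeq0,\qquad e_X=\Big(\mathbf 1_{|\alpha|\le D}\,X^\alpha/\sqrt{\alpha!}\Big)_\alpha .$$

Put $a_j=\mathbb E|\langle X,X'\rangle|^j/j!$. By (6), $a_j\le A^24^{-j}$ for even $j\le2D$. For odd $j<2D$, Cauchy–Schwarz gives
$$a_j\le\sqrt{\tfrac{j+1}{j}\,a_{j-1}a_{j+1}}\le\sqrt2\,A^24^{-j}.$$

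For $k+l=j\le2D$,
$$\sum_{|\alpha|=k,\,|\beta|=l}\frac{\|\mu_{\alpha+\beta}\|_2^2}{\alpha!\,\beta!}=\frac{\mathbb E\big[\operatorname{tr}(\Phi(X)\Phi(X'))\,\langle X,X'\rangle^j\big]}{k!\,l!}\le\tau^2\binom jk a_j .$$
Every nonzero block of $\Gamma-\Gamma^\circ$ has $D<k+l\le2D$. So by (2),
$$\|\Gamma_-\|_3^2\le\|\Gamma-\Gamma^\circ\|_2^2\le\tau^2\sum_{j=D+1}^{2D}2^ja_j\le\sqrt2\,\tau^2A^2\,2^{-D}.$$
Theorem 6 completes the proof. ∎

**Proof of Theorem 1.** The advantage depends only on the moments of $X$ of degree at most $2D$. By Carathéodory's theorem, a distribution on finitely many points of the compact support has the same moments. So assume that $X$ is finitely supported.

Use (5) with $v(x)=x$ and $w_x=\Pr[X=x]\,L_x(W)$. Orthogonality of the Hermite polynomials and (6) give
$$\mathbb Ez=1,\qquad\operatorname{sd}(z)\le A,\qquad\mathbb E\langle W,m\rangle=R^2.$$
Proposition 8 gives $\|\delta\|_{L^2}\le\varepsilon$. The Gaussian Poincaré inequality gives $\operatorname{sd}(h)\le R$. Hence
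$$\mathbb Eh\ge\frac{R^2-(A+2\varepsilon)R}{1+\varepsilon}\ge(1-\varepsilon)R^2-2AR .$$
Finally, Gaussian concentration gives $h(W)\ge\mathbb Eh-tR$ with probability at least $1-e^{-t^2/2}$. ∎

**Proof of Corollaries 2 and 3.** Take $D=\lceil2\log_2(8(r+N+2))\rceil$, with $N=n^p$ or $N=n^2$ respectively. Then $D=O_p(\log(r+n))$.

In each case we choose $X=R\,x^{\otimes p}$, with $p=2$ for sparse PCA, so that the $j$th term of (6) is at most $2^{-j}$. Theorem 1 then applies to $R\mathcal K$ with $A=2$ and $\varepsilon\le1/2$. Taking $t=R/8$ shows that, for $R\ge32$,
$$\Pr[h_{\mathcal K}(W)\ge R/4]\ge1-e^{-R^2/128}.$$

*Tensor PCA.* Let $x$ be uniform on $\{\pm n^{-1/2}\}^n$, so that $\mathbb E\langle x,x'\rangle^\ell\le(\ell/n)^{\ell/2}$. Since $j!\ge(j/e)^j$, the $j$th term of (6) is at most
$$\big(4eR^2\,p^{p/2}j^{p/2-1}n^{-p/2}\big)^j .$$
So we may take
$$R^2=\frac{n^{p/2}}{8e\,p^{p/2}(2D)^{p/2-1}}.$$
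As $r\le4^n$, we have $R^2=\Omega_p(n)$. This proves Corollary 2.

*Sparse PCA.* Fix $k$ disjoint blocks of $\lfloor n/k\rfloor$ coordinates. Let $x$ have one entry $\pm k^{-1/2}$ in each block, with uniform position and sign. Then $k\langle x,x'\rangle$ is a sum of $T$ independent signs, where $T$ is binomial with mean at most $2k^2/n$. The standard bound $\mathbb ET^j\le(\mathbb ET+j)^j$ gives
$$\mathbb E\langle x,x'\rangle^{2j}\le(2j)^j\,(2/n+j/k^2)^j.$$
The $j$th term of (6) is therefore at most $\big(16eR^2(1/n+D/k^2)\big)^j$. Taking $R^{-2}=32e\,(1/n+D/k^2)$ proves Corollary 3. ∎

## 5. Two inequalities on the cube

Write $y^S=\prod_{i\in S}y_i$.

**Theorem 9.** Let $\mu_S\in\mathbb S^r$, for $S\subseteq[N]$, be arbitrary.

(a) If $q>2$, $0<w\le1$ and $0\le\rho\le w^2/\sqrt{2q}$, then
$$\mathbb E\Big\|\Big(\sum_S\rho^{|S|}\mu_SU^S\Big)_-\Big\|_q^q\le\|\Gamma_-\|_q^q,\qquad\Gamma=\big(w^{|S|+|T|}\mu_{S\triangle T}\big)_{S,T}.$$

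(b) We have
$$\mathbb E\Big\|\Big(\sum_S\mu_SU^S\Big)_-\Big\|_2^2\le\|\Gamma_-\|_2^2,\qquad\Gamma=\big(2^{|S|+|T|}\mu_{S\cup T}\big)_{S,T}.$$

*Proof.* We treat both parts together. In (a), let $\Theta=\{\pm1\}$. In (b), let $\Theta=\{0,1\}$ and set $q=2$, $w=2$, $\rho=1$. Put $\psi_\theta=(1,w\theta)^\top$ and $\gamma=q/(q-1)$.

**Step 1: a two-point claim.** *Suppose $M(y)=M_0+yM_1\succeq0$ for $y=\pm1$. Then there is a matrix $G\succeq0$ such that*
$$(\psi_\theta\otimes I)^\top G\,(\psi_\theta\otimes I)=M_0+\rho\theta M_1\quad(\theta\in\Theta),\qquad\operatorname{tr}G^\gamma\le\mathbb E_y\operatorname{tr}M(y)^\gamma .$$

Define symmetric $P_0,P_1$ by $P_0+\theta P_1=(M_0+\rho\theta M_1)^{1/2}$ for both $\theta\in\Theta$. Let $F$ be the block row $(P_0\ \ P_1/w)$, and let $G=F^\top F$. The required identities hold. The nonzero eigenvalues of $G$ are those of $FF^\top=P_0^2+w^{-2}P_1^2$.

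To bound the trace we use Klein's principle. If $\sum_kf_k(a)g_k(b)\ge0$ for all $a,b\ge0$, then $\sum_k\operatorname{tr}(f_k(P)g_k(P'))\ge0$ for all $P,P'\succeq0$. This follows by expanding in eigenbases of $P$ and $P'$.

*Case (b).* Here $P_0=M_0^{1/2}$ and $P_1=(M_0+M_1)^{1/2}-M_0^{1/2}$. Klein's principle applied to $a(\sqrt b-\sqrt a)^2\le(b-a)^2$ gives $\operatorname{tr}(M_0P_1^2)\le\operatorname{tr}M_1^2$. Also $P_1^2\preceq2(M_0+M_1)+2M_0\preceq6M_0$. Therefore
$$\operatorname{tr}G^2=\operatorname{tr}M_0^2+\tfrac12\operatorname{tr}(M_0P_1^2)+\tfrac1{16}\operatorname{tr}P_1^4\le\operatorname{tr}M_0^2+\tfrac78\operatorname{tr}M_1^2\le\mathbb E_y\operatorname{tr}M(y)^2.$$

*Case (a).* Here $P_0^2+P_1^2=M_0$, so
$$FF^\top=M_0+(w^{-2}-1)P_1^2\preceq w^{-2}M_0 .$$
The function $P\mapsto\operatorname{tr}P^\gamma$ is convex. Since $1<\gamma<2$, the function $t^{\gamma-1}$ is operator monotone. Hence
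$$\operatorname{tr}G^\gamma-\operatorname{tr}M_0^\gamma\le\gamma(w^{-2}-1)\operatorname{tr}\big((FF^\top)^{\gamma-1}P_1^2\big)\le2w^{-4}\operatorname{tr}\big(M_0^{\gamma-1}P_1^2\big).\tag{7}$$

For $a,b\ge0$ we have
$$(\gamma-1)\,a^{\gamma-1}(\sqrt b-\sqrt a)^2\le b^\gamma-a^\gamma-\gamma a^{\gamma-1}(b-a).$$
This is clear for $a=0$. Otherwise scale to $a=1$ and $b=s^2$. The right side minus the left is then $s\,[s^{2\gamma-1}-1-(2\gamma-1)(s-1)]$, which is nonnegative by convexity.

Apply Klein's principle to this inequality with $P=M_0$ and $P'=M_0+\rho\theta M_1$, and average over $\theta=\pm1$. Since $P_1^2\preceq\mathbb E_\theta(P_0+\theta P_1-M_0^{1/2})^2$, we obtain
$$(\gamma-1)\operatorname{tr}\big(M_0^{\gamma-1}P_1^2\big)\le\Xi(\rho),\qquad\Xi(t):=\mathbb E_\theta\operatorname{tr}(M_0+t\theta M_1)^\gamma-\operatorname{tr}M_0^\gamma .\tag{8}$$

Next we show that $\Xi(\rho)\le\rho^2\,\Xi(1)$. For some $c_\gamma>0$ and all $u\ge0$,
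$$u^\gamma=c_\gamma\int_0^\infty\Big(\frac us-1+\frac s{u+s}\Big)s^{\gamma-1}\,ds.$$
The matrix $E_s=(M_0+s)^{-1/2}M_1(M_0+s)^{-1/2}$ has norm less than $1$. Expanding the resolvent gives, for $0\le t\le1$,
$$\Xi(t)=c_\gamma\sum_{k\ge1}t^{2k}\int_0^\infty\operatorname{tr}\big((M_0+s)^{-1}E_s^{2k}\big)\,s^\gamma\,ds .$$
All coefficients are nonnegative, so $\Xi(\rho)\le\rho^2\,\Xi(1)$.

Since $\gamma-1\ge1/q$, inequalities (7) and (8) now give
$$\operatorname{tr}G^\gamma-\operatorname{tr}M_0^\gamma\le2w^{-4}q\rho^2\,\Xi(1)\le\Xi(1).$$
This proves the claim.

**Step 2: duality.** For symmetric matrices $(\Psi_\theta)_{\theta\in\Theta}$ of any dimension, put
$$\Lambda(y)=\sum_\theta(1+\rho\theta y)\Psi_\theta,\qquad H=\sum_\theta\psi_\theta\psi_\theta^\top\otimes\Psi_\theta .$$
Let $\mathcal I=\mathbb E_y\|\Lambda(y)_-\|_q^q$. Apply Step 1 to $M(y)=(\Lambda(y)_-)^{q-1}$, for which $\mathbb E_y\operatorname{tr}M(y)^\gamma=\mathcal I$. By Hölder's inequality,
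$$\mathcal I=-\mathbb E_y\operatorname{tr}(M(y)\Lambda(y))=-\operatorname{tr}(GH)\le\|G\|_\gamma\|H_-\|_q\le\mathcal I^{1/\gamma}\|H_-\|_q .$$
Thus $\mathcal I\le\|H_-\|_q^q$.

**Step 3: tensorization.** The monomials $\theta^S$ form a basis for the functions on $\Theta^N$. So there are symmetric matrices $(\Psi_\theta)_{\theta\in\Theta^N}$ with $\mu_S=\sum_\theta\theta^S\Psi_\theta$ for all $S$. For $0\le i\le N$, let
$$H^{(i)}=\sum_{\theta\in\Theta^N}\ \prod_{j\le i}(1+\rho\theta_jU_j)\ \Big(\bigotimes_{j>i}\psi_{\theta_j}\psi_{\theta_j}^\top\Big)\otimes\Psi_\theta .$$
Applying Step 2 conditionally on $U_1,\dots,U_{i-1}$ shows that $\mathbb E\|H^{(i)}_-\|_q^q$ is nonincreasing in $i$.

We have $H^{(N)}=\sum_S\rho^{|S|}\mu_SU^S$. We also have $H^{(0)}=\Gamma$, because $\theta^S\theta^T$ equals $\theta^{S\triangle T}$ in case (a) and $\theta^{S\cup T}$ in case (b). ∎

## 6. Proof of Theorem 4

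Let $\mathcal X$ be the support of $x=(V,Z)$, and let $v(x)=V$. We use (5) with $\tau=r+N+2$ and the weights
$$w_x=\Pr[x]\sum_{|S|\le2D}\rho^{|S|}Z^SU^S .$$
Orthogonality gives
$$\mathbb Ez=1,\qquad\operatorname{sd}(z)\le\rho A,\qquad\mathbb E\langle U,m\rangle=\rho\,\mathbb E\langle Z,V\rangle .$$

Let $v^*$ attain $h(y)$ in the closure of the feasible set. Flipping $y_i$ lowers $h$ by at most $2|v_i^*|$, and $|v^*|\le R$. Write $U^{(i)}$ for $U$ with bit $i$ flipped. The Poincaré inequality on the cube gives
$$\operatorname{Var}h\le\frac12\sum_i\mathbb E\big(h(U)-h(U^{(i)})\big)_+^2\le2R^2.$$
So the theorem follows from (5) once we show that $\|\delta\|_{L^2}\le\sqrt A\,\tau^22^{-D}$.

Put $\mu_S=\mathbb E[Z^S\Phi(x)]$ for $|S|\le2D$, and $\mu_S=0$ otherwise. Then $\sum_xw_x\Phi(x)=\sum_S\rho^{|S|}\mu_SU^S$. The hypothesis on $\rho$ allows us to apply Theorem 9(a) with
$$q=3+\log(N/D),\qquad w=1/60 .$$
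Let $\Gamma^\circ$ be the part of $\Gamma$ with $|S|,|T|\le D$. It equals $\mathbb E[e_Ze_Z^\top\otimes\Phi(x)]$ for $e_Z=(\mathbf 1_{|S|\le D}\,w^{|S|}Z^S)_S$, so it is PSD. By Theorem 9(a) and (2),
$$\|\delta\|_{L^2}\le\|\Gamma-\Gamma^\circ\|_q .$$

We use Bonami's inequality [O'D, Ch. 9]: a polynomial $f$ of degree at most $k$ satisfies $\|f(U)\|_{L^4}\le3^{k/2}\|f(U)\|_{L^2}$. By the triangle inequality for $\sum_af_a^2$ in $L^2$, it also holds for vector-valued $f$ with the Euclidean norm.

**The size of the coefficients.** Let $\Lambda(y)=\sum_S\mu_Sy^S$ and $\sigma^2=\mathbb E\|\Lambda(U)\|_2^2=\sum_S\|\mu_S\|_2^2$. The polynomial $\|\Lambda(y)\|_2^2$ has degree at most $4D$. The advantage bound and Bonami's inequality give
$$\mathbb E\|\Lambda(Z)\|_2^2\le A\,\big(\mathbb E\|\Lambda(U)\|_2^4\big)^{1/2}\le A\,3^{2D}\sigma^2 .$$
Hence $\sigma^2=\mathbb E\operatorname{tr}(\Phi(x)\Lambda(Z))\le\tau\sqrt A\,3^D\sigma$, and so
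$$\sigma\le\tau\sqrt A\,3^D .$$

**The tail of $\Gamma$.** Let $\Gamma^{k,l}$ be the block of $\Gamma$ with $|S|=k$ and $|T|=l$, and put $j=k+l$. Given unit block vectors $(u_S)_{|S|=k}$ and $(u'_T)_{|T|=l}$, form the polynomials $u(y)=\sum_Su_Sy^S$ and $u'(y)=\sum_Tu'_Ty^T$. By Hölder's and Bonami's inequalities,
$$\sum_{S,T}u_S^\top\mu_{S\triangle T}\,u'_T=\mathbb E\big[u(U)^\top\Lambda(U)\,u'(U)\big]\le3^{j/2}\sigma .$$
Thus $\|\Gamma^{k,l}\|_\infty\le(\sqrt3\,w)^j\sigma$.

Next, $\binom Nk(D/N)^k\le(1+D/N)^N\le e^D$. So for $j>D$,
$$\operatorname{rank}\Gamma^{k,l}\le\tau\binom Nk\le\tau e^{D}(N/D)^k\le\tau e^{qj}.$$
It follows that $\|\Gamma^{k,l}\|_q\le\tau\sigma(\sqrt3\,ew)^j$.

Every block of $\Gamma-\Gamma^\circ$ has $j>D$, and there are at most $j+1\le2^j$ blocks for each $j$. Since $2\sqrt3\,ew<1/6$,
$$\|\Gamma-\Gamma^\circ\|_q\le\tau\sigma\sum_{j>D}6^{-j}\le\sqrt A\,\tau^2\,2^{-D}.\qquad∎$$

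## 7. Planted subsets and planted clique

If the planting forces a random set of coordinates to equal $+1$, no resampling is needed.

**Proposition 10.** Let $x$ be a finitely supported random variable, and let $\theta=\theta(x)\subseteq[N]$. Put
$$A^2=\sum_{|S|\le2D}48^{|S|}\Pr[S\subseteq\theta]^2,\qquad L_x(y)=\sum_{S\subseteq\theta(x),\ |S|\le2D}y^S .$$
For any PSD-valued $\Phi$ with $\operatorname{tr}\Phi\le\tau$, the matrix $\Lambda(y)=\mathbb E_x[L_x(y)\Phi(x)]$ satisfies
$$\mathbb E\|\Lambda(U)_-\|_2^2\le\tau^2A^2\,2^{-D}.$$

*Proof.* Apply Theorem 9(b) with $\mu_S=\mathbb E[\mathbf 1_{S\subseteq\theta}\Phi(x)]$ for $|S|\le2D$, and $\mu_S=0$ otherwise. Note that $\|\mu_S\|_2\le\tau\Pr[S\subseteq\theta]$.

The part $\Gamma^\circ$ of $\Gamma$ with $|S|,|T|\le D$ is PSD as before, since $\mathbf 1_{S\cup T\subseteq\theta}=\mathbf 1_{S\subseteq\theta}\mathbf 1_{T\subseteq\theta}$. Every other block has $|S\cup T|>D$. For a fixed set $B$,
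$$\sum_{S\cup T=B}4^{|S|+|T|}=(4+4+16)^{|B|}=24^{|B|}.$$
By (2),
$$\|\Gamma_-\|_2^2\le\tau^2\sum_{D<|B|\le2D}24^{|B|}\Pr[B\subseteq\theta]^2\le\tau^2A^2\,2^{-D}.\qquad∎$$

**Proof of Theorem 5.** Encode the graph by $U\in\{\pm1\}^{\binom n2}$, with $+1$ for an edge. Set
$$k=\lfloor n^{1/2-\eta}\rfloor,\qquad D=\lfloor(\eta\log n/28)^2\rfloor .$$
Let $x$ be the indicator vector of a uniformly random $k$-set, and let $\theta(x)$ be the set of pairs inside it.

We first bound $A$. An edge set touching exactly $s$ vertices lies in $\theta$ with probability at most $(k/n)^s$. For $0<t\le1$,
$$\sum_{S\subseteq\binom{[s]}2,\ |S|\le2D}48^{|S|}\le t^{-2D}(1+48t)^{s^2/2}\le t^{-2D}e^{24ts^2}.$$
If $s^2\le D$, take $t=1$. Otherwise take $t=D/s^2$, which gives $\exp(4D\log(s/\sqrt D)+24D)$. In both cases the sum is at most $e^{28s\sqrt D}\le n^{\eta s}$. Summing over vertex sets,
$$A^2\le1+\sum_{s\ge2}n^s(k/n)^{2s}n^{\eta s}\le1+\sum_{s\ge2}n^{-\eta s}=1+o(1).$$

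Now add the constraints $\operatorname{tr}V=k$ and $V_{ij}\ge0$ to the given relaxation. The result $\mathcal K'$ has size at most $r+n^2$ and contains every planted $xx^\top$. Define
$$\nu_y(V)=\sum_{i<j}\frac{1-y_{ij}}2\,V_{ij},\qquad g(y)=\inf_{V\in\mathcal K'}\nu_y(V)\ge0 .$$
The supremum of (1) over $\mathcal K'$ is $k-g(U)$. So it suffices to show that $g(U)\to0$ in probability.

Apply Lemma 7 to $\mathcal K'$ with $v(x)=xx^\top$, weights $w_x=\Pr[x]\,L_x(U)$, and objective $-\nu_U$. It gives
$$0\le(z+\delta)\,g(U)\le\nu_U(m)+\delta k^2 .$$
For each $e\in\theta(x)$ we have $\mathbb E_U[L_x(U)(1-U_e)]=0$. Hence $\mathbb E\,\nu_U(m)=0$. By Proposition 10,
$$\mathbb E\big[(z+\delta)\,g(U)\big]\le k^2(r+n^2+1)\,A\,2^{-D/2}.$$
This is $o(1)$ when $r\le n^{c\eta^2\log n}$ and $c$ is a small enough absolute constant.

Finally, $\mathbb Ez=1$ and $\operatorname{Var}z\le A^2-1=o(1)$. So $z+\delta\ge1/2$ with probability $1-o(1)$. Markov's inequality now shows that $g(U)\to0$ in probability. ∎
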